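\documentclass[10pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rc}{R_{\mathrm c}}
\newcommand{\dH}{d_{\mathrm H}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\dist}{dist}
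\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{The Widom-Rowlinson model:\\ Sharp asymptotics and capillary waves for the critical droplet}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider the Widom-Rowlinson model on a two-dimensional torus, at inverse temperature $\beta\to\infty$ and at an activity that exceeds the coexistence value by a fixed factor. Den Hollander, Jansen, Koteck\'y and Pulvirenti estimated the probability that the halo has nearly critical volume up to a factor $\e^{O(\beta^{1/3})}$, and conjectured the coefficient of $\beta^{1/3}$. We determine this probability up to a factor $1+o(1)$. The coefficient of $\beta^{1/3}$ is fixed by the vanishing of the ground state energy of a quartic oscillator, and the prefactor is an explicit multiple of $\beta^{5/6}$. The result is a special case of a local limit theorem for the halo volume. That theorem covers every volume between those of one disk and of the whole torus, and holds in exponentially small windows. We also prove that the boundary of the droplet converges, on scale $\beta^{-1/2}$, to an explicit Gaussian process.
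\end{abstract}

\noindent{\it AMS subject classifications.} 60D05, 60F10, 60F17, 60K35; 82B21, 82B24.

{\small\tableofcontents}

\section{Model, results and background}

\subsection{Introduction and outline}

The Widom-Rowlinson model \cite{WR} is a continuum fluid whose energy is determined by the area covered by unit disks around the particles. It has a vapour-liquid phase transition \cite{Ru,CCK}. A supersaturated vapour condenses by forming a \emph{critical droplet}, and the equilibrium weight of this droplet is the static ingredient of the nucleation rate. Den Hollander, Jansen, Koteck\'y and Pulvirenti \cite{dHJKP} found the leading term in the logarithm of this weight at low temperature, and gave bounds on the next term. In this paper we find the asymptotics of the weight itself.

Section~\ref{s:model} defines the model and Section~\ref{s:target} recalls what is known. Section~\ref{s:shape} identifies the optimal shapes at all volumes. Section~\ref{s:main} contains the main theorem (Theorem~\ref{t:main}), its form for the critical droplet (Corollary~\ref{c:crit}), and the limit theorem for the boundary (Theorem~\ref{t:clt}). Section~\ref{s:outline} describes the rest of the paper.

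\subsection{The Widom-Rowlinson model}\label{s:model}

Fix $L>4$ and $\kappa>1$, and let $\T=\R^2/(L\Z)^2$. For closed $F\subset\T$, write $|F|$ for its area and $F^+=\{x\colon\dist(x,F)\le1\}$ for its \emph{halo}. The Hausdorff distance is denoted by $\dH$. A configuration is a finite set $\gamma\subset\T$, and $V(\gamma)=|\gamma^+|$ is its halo volume. Put
\[
z=\kappa\beta,
\]
and let $\nu$ be the measure that equals $\frac{z^N}{N!}\dd x_1\cdots\dd x_N$ on configurations with $N$ points. We study
\[
\mu_\beta(\dd\gamma)=\Xi_\beta^{-1}\e^{-\beta V(\gamma)}\nu(\dd\gamma),\qquad \Xi_\beta=\int\e^{-\beta V}\dd\nu,\qquad\beta\to\infty.
\]
This is the Gibbs measure with energy $V-\pi N$ whose activity is $\kappa$ times the coexistence value $\beta\e^{-\pi\beta}$.

\subsection{Key target: the weight of the critical droplet}\label{s:target}

Define
\[
\Rc=\frac{\kappa}{\kappa-1},\qquad G_\kappa=\frac{\kappa^{2/3}}{\kappa-1},\qquad I_{\mathrm c}=\frac{\pi\kappa}{\kappa-1}+(\kappa-1)L^2,
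\]
and
\[
P_\beta(C)=\mu_\beta\bigl(|V-\pi\Rc^2|\le C\beta^{-2/3}\bigr).
\]
The main theorem of \cite[Section 1.5]{dHJKP} assumes that $\Rc<\frac L\pi+\frac12$ and that $C$ is large. It says that all limit points of
\begin{equation}\label{e:old}
\beta^{-1/3}\log\bigl(\e^{\beta I_{\mathrm c}}P_\beta(C)\bigr)
\end{equation}
lie in $[0,2\pi G_\kappa\tau^*]$, for an explicit $\tau^*\in[1.60,1.61]$. The authors conjecture that \eqref{e:old} converges. They reduce this to three conditions, whose verification they announce for a later paper. Convergence of \eqref{e:old} determines $P_\beta(C)$ up to a factor $\e^{o(\beta^{1/3})}$. Our target is a factor $1+o(1)$.

\subsection{Shape of the droplet: an isoperimetric inequality on the torus}\label{s:shape}

For $v\in(\pi,L^2)$ put
\[
R_+=\sqrt{v/\pi},\qquad R_0=L/2\pi,\qquad R_-=\sqrt{(L^2-v)/\pi}.
\]
Three kinds of sets compete. We label them by $w\in\{+1,0,-1\}$, and abbreviate $\pm1$ to $\pm$ in subscripts. The table also gives the area $\Delta_w(v)$ of the layer $F^+\setminus F$.
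\begin{center}
\begin{tabular}{cll}
$w$ & set $F$ & $\Delta_w(v)$\\ \hline
$+1$ & disk of radius $R_+-1$ & $\pi(2R_+-1)$\\
$0$ & horizontal or vertical strip of width $v/L-2$ & $2L$\\
$-1$ & complement of an open disk of radius $R_-+1$ & $\pi(2R_-+1)$
\end{tabular}
\end{center}
Let $\Delta=\min_w\Delta_w$. The type $w$ and its sets are called \emph{optimal} for $v$ if $\Delta_w(v)=\Delta(v)$. The three types are optimal on $(\pi,v_1]$, $[v_1,v_2]$ and $[v_2,L^2)$, respectively, where
\[
v_1=\pi\bigl(\tfrac L\pi+\tfrac12\bigr)^2<v_2=L^2-\pi\bigl(\tfrac L\pi-\tfrac12\bigr)^2 .
\]

\begin{theorem}[Optimal shapes]\label{t:iso}
Let $v\in(\pi,L^2)$. If $F\subset\T$ is closed and $|F^+|\le v$, then $|F|\le v-\Delta(v)$. Equality holds if and only if $F$ is optimal for $v$.
\end{theorem}

The range $v<v_1$ is the one treated in \cite[Section 1.4]{dHJKP}. The proof below also handles halos that wrap around the torus.

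\subsection{Fluctuations of the droplet: sharp asymptotics}\label{s:main}

For $s\ge0$, let $\mathsf E(s)$ be the lowest eigenvalue of the quartic oscillator
\begin{equation}\label{e:osc}
-\frac{\dd^2}{\dd b^2}+\frac14\Bigl(\frac{b^2}2+s\Bigr)^2+\frac32\,b\qquad\text{on }L^2(\R).
\end{equation}
Appendix~\ref{app} shows that $\mathsf E$ has exactly one zero $\sigma$, and that
\[
1.11<\sigma<1.16 .
\]
Put $I_w(v)=\kappa\Delta_w(v)+(\kappa-1)(L^2-v)$, and define $D_\beta=D_{\beta,+}+D_{\beta,0}+D_{\beta,-}$ by
\begin{equation}\label{e:dens}
\begin{aligned}
D_{\beta,\pm}(v)&=\frac{L^2z^{3/2}}{4\pi^2R_\pm^{5/2}}\exp\Bigl(-\beta I_\pm(v)+2\pi\sigma\bigl[zR_\pm(R_\pm\mp1)^2\bigr]^{1/3}\Bigr),\\
D_{\beta,0}(v)&=\frac{z}{\pi L}\exp\Bigl(-\beta I_0(v)+2\sigma Lz^{1/3}\Bigr).
\end{aligned}
\end{equation}

\begin{theorem}[Local limit theorem for the halo volume]\label{t:main}
Let $\pi<v'<v''<L^2$. There is a $c>0$ such that, uniformly over intervals $A\subset[v',v'']$ of length at least $\e^{-c\beta}$,
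\[
\mu_\beta(V\in A)=[1+o(1)]\int_AD_\beta(v)\,\dd v,\qquad\beta\to\infty .
\]
\end{theorem}

Some lower bound on the length is needed, because the law of $V$ has atoms, for instance at $2\pi$.

\begin{corollary}[Weight of the critical droplet]\label{c:crit}
Let $\Rc<\frac L\pi+\frac12$. For every $C>0$,
\[
P_\beta(C)=[1+o(1)]\,\frac{CL^2(\kappa-1)^{5/2}}{2\pi^2\kappa}\;\beta^{5/6}\,\exp\bigl(-\beta I_{\mathrm c}+2\pi\sigma G_\kappa\beta^{1/3}\bigr).
\]
\end{corollary}

For all other $\kappa$ with $\pi\Rc^2<L^2$, the asymptotics of $P_\beta(C)$ follow in the same way by integrating \eqref{e:dens}.

To describe the boundary, let $A_k,A_k^*$ be independent standard normal variables and put
\[
\cX(u)=\sum_{k\ge2}\frac{A_k\cos ku+A_k^*\sin ku}{\sqrt{\pi(k^2-1)}} .
\]

\begin{theorem}[Capillary waves]\label{t:clt}
Let $1<R<\frac L\pi+\frac12$. Condition $\mu_\beta$ on $V\in A_\beta$, where $A_\beta$ are intervals of length $\e^{-o(\beta)}$ that shrink to $\pi R^2$. With probability tending to one, the halo is star-shaped around its barycentre. Its radial function $\mathsf r$ satisfies
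\[
\sqrt{\kappa\beta/R}\,\bigl(\mathsf r-\sqrt{V/\pi}\,\bigr)\Longrightarrow\cX\qquad\text{in }C[0,2\pi].
\]
In particular, in the setting of Corollary~\ref{c:crit}, $\sqrt{(\kappa-1)\beta}\,(\mathsf r-\Rc)\Longrightarrow\cX$.
\end{theorem}

\begin{remark}[The conjecture]\label{r:conj}
By Corollary~\ref{c:crit}, the quantity \eqref{e:old} converges to $2\pi G_\kappa\sigma$. The limit conjectured in \cite{dHJKP} is $2\pi G_\kappa(\tau^*-p^*)$, where $p^*$ is defined through the principal eigenvalue $\lambda(p,0)$ of an operator $\mathbf K_{p,0}$. We show in Remark~\ref{r:op} that $\lambda(p,0)=1$ exactly when $p=-\sigma$. The conjecture therefore holds if $p^*$ is normalised by $\lambda(p^*-\tau^*,0)=1$. The printed equation $\lambda(p^*,0)=1$ omits this shift. Read literally, it would give a limit above the upper bound of \cite{dHJKP}.
\end{remark}

\begin{remark}[Metastability]
Our results are static. A formula of the same precision for the crossover time would also need a kinetic factor, which we do not study.
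\end{remark}

\begin{remark}[Broader context]\mbox{}
\begin{itemize}
\item[(a)] Droplet prefactors have been computed non-rigorously by Langer \cite{La}, by G\"unther, Nicole and Wallace \cite{GNW}, and by Voloshin \cite{Vo}. Section~\ref{s:heur} compares our prefactor with the last of these. Gaussian limits for lattice interfaces under an area constraint are proved in \cite{DH,HMW}. For the ordinary perimeter on the torus, the optimality of disks, strips and complements of disks is classical \cite{HHM}.
\item[(b)] From \cite{dHJKP} we take the reduction to boundary particles, the effective interface model, and the idea of describing it by a transfer operator. Our coordinates resemble Hilhorst's two sets of angles for Voronoi cells \cite{Hi}, and the area is expanded as in Hurwitz's proof of the isoperimetric inequality. Proving Gaussian limits by a small change of variables is a method from random matrix theory \cite{Jo,BLS}. The treatment of the constraints is a form of the method of collective coordinates \cite{La}.
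\end{itemize}
\end{remark}

\subsection{Outline of the paper}\label{s:outline}

Section~\ref{s:iso} proves Theorem~\ref{t:iso} and discards configurations that are far from an optimal set. Section~\ref{s:heur} explains the prefactor informally. Section~\ref{s:geo} writes the remaining probability as a surface integral. Section~\ref{s:prep} analyses the interface model that governs this integral. Section~\ref{s:proof} evaluates the integral and proves the results of Section~\ref{s:main}.

\section{Shape of the droplet}\label{s:iso}

Section~\ref{s:isoproof} proves Theorem~\ref{t:iso} by symmetrisation. Section~\ref{s:coarse} draws the probabilistic consequences.

\subsection{Optimal sets}\label{s:isoproof}

We use the Brunn-Minkowski inequality in the following form \cite[Sections 8.1--8.2]{BZ}. A compact $F\subset\R^2$ of positive area satisfies $|F^+|-|F|\ge2\sqrt{\pi|F|}+\pi$, with equality only for disks. A \emph{column} of $\T$ is a set $\{x=\text{const}\}$, and a \emph{row} is a set $\{y=\text{const}\}$.

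\begin{lemma}\label{l:pair}
Let $F,G\subset\T$ be closed sets of positive area with $\dist(F,G)\ge1$ and
\begin{equation}\label{e:tight}
\gap(F,G):=L^2-|F|-|G|\le\min\bigl\{2\sqrt{\pi|F|}+\pi,\ 2L,\ 2\sqrt{\pi|G|}+\pi\bigr\}.
\end{equation}
Then one of the following holds: $F$ is a disk and the gap equals the first entry; $F$ is a strip and the gap equals the second entry; $G$ is a disk and the gap equals the third entry.
\end{lemma}

In each case, comparing areas shows that the other set is the closure of the complement of the halo of the named set.

\begin{proof}
{\bf 1. Two special cases.} Both statements below remain true when the axes, or the two sets, are interchanged.

(i) \emph{If $F$ and $G$ both meet every column, then the second alternative holds.} Indeed, $f=\min\{\dist(\cdot,F),1\}$ satisfies $\gap\ge\int|\nabla f|\ge\int|\partial_yf|\ge2L$. By \eqref{e:tight} these are equalities. So $f$ depends on $y$ only and has total variation $2$ along a column. Hence $F=\{f=0\}$ is a strip.

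(ii) \emph{If $G$ contains a row and a column, then the first alternative holds.} Cut $\T$ along them and apply the Brunn-Minkowski inequality.

\medskip\noindent{\bf 2. Symmetrisation.} Put $\ell=L/2>2$. Write $F_x$ for the section of $F$ by the column at $x$, and $|F_x|$ for its length. If $F_x$ and $G_{x'}$ are non-empty and $|x-x'|<1$, then
\begin{equation}\label{e:fibre}
|F_x|+|G_{x'}|+2\sqrt{1-(x-x')^2}\le L .
\end{equation}
Replace each non-empty $F_x$ by the closed arc of the same length centred at $y=0$, and each non-empty $G_x$ by the one centred at $y=\ell$. The sets stay closed and keep their areas. By \eqref{e:fibre} their distance stays at least $1$. Then do the same along rows, and call the result $(F^*,G^*)$. Finally, enlarge the sets to
\[
G'=\{\dist(\cdot,F^*)\ge1\},\qquad F'=\{\dist(\cdot,G')\ge1\}.
\]
The pair $(F',G')$ satisfies \eqref{e:tight}, and each of the two sets consists of all points at distance at least $1$ from the other. On $[-\ell,\ell]^2$, the indicator of $F'$ is a non-increasing function of $|x|$ and $|y|$, and that of $G'$ is a non-decreasing one.

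\medskip\noindent{\bf 3. The lemma holds for $(F',G')$.} Suppose one of the sets contains a column and one contains a row. Since a column meets a row, it is the same set, and (ii) applies. So we may assume that neither set contains a column. Then the projections of $F'$ and $G'$ on the $x$-axis are $\{|x|\le\ell-p\}$ and $\{|x|\ge q\}$ with $p,q\in[0,1)$. By symmetry we may take $p\ge q$. We show that $p=0$, after which (i) applies.

Let $A,B,U$ be a quarter of $|F'|$, $|G'|$, $\gap(F',G')$. Integrating \eqref{e:fibre} along $x=t(\ell-p)$, $x'=q+t(\ell-q)$, $0\le t\le1$, gives
\[
\frac A{\ell-p}+\frac B{\ell-q}+\Gamma(p,q)\le\ell,\qquad\Gamma(p,q)=\int_0^1\sqrt{1-(tp+(1-t)q)^2}\,\dd t .
\]
Put $P=\frac{(\ell-1)p}{\ell-p}$ and $Q=\frac{(\ell-1)q}{\ell-q}$, so that $0\le Q\le P<1$. After multiplication by $\ell$ the inequality reads
\[
U\ge\ell\,\Gamma(p,q)+\frac{A}{\ell-1}(P-Q)+\frac{A+B}{\ell-1}\,Q .
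\]
By \eqref{e:tight} we have $U\le\ell$, and hence $A+B\ge\ell(\ell-1)$. We also have $U\le\sqrt{\pi A}+\frac\pi4\le\frac A{\ell-1}+\frac\pi4\ell$. Therefore $U(1-P+Q)\ge\ell[\Gamma(p,q)-\frac\pi4(P-Q)+Q]$. Using $U\le\ell$ again, we obtain
\begin{equation}\label{e:Gup}
\Gamma(p,q)\le(1-\tfrac\pi4)(1-P)+\tfrac\pi4(1-Q).
\end{equation}

For a bound in the other direction, note that $1-\Gamma$ is a power series in $(p,q)$ with non-negative coefficients and no terms of degree below two. Since $\Gamma(1,0)=\frac\pi4$, this gives
\[
\Gamma(p,q)-\Gamma(1,q)\ge\Gamma(p,0)-\Gamma(1,0)\ge(1-\tfrac\pi4)(1-p^2).
\]
Moreover $1-(t+(1-t)q)^2\ge(1-q)(1-t^2)$, so $\Gamma(1,q)\ge\frac\pi4\sqrt{1-q}$. As $\ell\ge2$, we have $1-Q\le\frac{2(1-q)}{2-q}\le\sqrt{1-q}$ and $P\ge\frac p{2-p}$. Comparison with \eqref{e:Gup} yields $\frac p{2-p}\le p^2$. Since $p<1$, this forces $p=0$.

\medskip\noindent{\bf 4. Return to $(F,G)$.} Equality holds in \eqref{e:tight} for $(F',G')$, so the enlargement added no area. Both $F'$ and $G'$ are closures of their interiors, and therefore $(F^*,G^*)=(F',G')$. The passage from $F,G$ to $F^*,G^*$ preserves the length of the projection on the $x$-axis and the maximal length of a column section.

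If $F^*$ is a horizontal strip, then $F$ and $G$ meet every column. If it is a vertical strip, then both contain a column and so meet every row. In both cases (i) applies.

If $F^*$ is a disk, then $G$ contains a column. Also $|F|<|G|$, because $2|F|+\gap\le2\pi(\frac L\pi-\frac12)^2+2L<L^2$. Repeat the argument with the axes interchanged. Either (i) applies, or $G$ also contains a row and (ii) applies. The case where $G^*$ is a disk is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:iso}]
Optimal sets give equality. Conversely, let $|F^+|\le v$ and $|F|\ge v-\Delta(v)$, and put $G=\{\dist(\cdot,F)\ge1\}$. Then $|F|\ge\pi(R_+-1)^2$, $|G|\ge\pi R_-^2$ and $\gap(F,G)\le\Delta(v)$. The three entries in \eqref{e:tight} are at least $\Delta_+$, $\Delta_0$ and $\Delta_-$. By Lemma~\ref{l:pair}, $\gap(F,G)=\Delta(v)$, so that $|F|=v-\Delta(v)$ and $|G|=L^2-v$, and $F$ is optimal.
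\end{proof}

\subsection{Only nearly optimal configurations matter}\label{s:coarse}

\begin{lemma}\label{l:coarse}
{\rm(a)} For $v_0\in(\pi,L^2)$ and $\delta>0$ there is a $c>0$ such that
\[
\nu\bigl(V\le v_0+c,\ \dH(\gamma,F_0)>\delta\text{ for all $F_0$ optimal for }v_0\bigr)=O\bigl(\e^{z(v_0-\Delta(v_0)-c)}\bigr).
\]
{\rm(b)} $\Xi_\beta=[1+o(1)]\,\e^{(\kappa-1)\beta L^2}$.
\end{lemma}

Part (b) is also in \cite[Section 2.3]{dHJKP}.

\begin{proof}
Divide $\T$ into $k^2$ equal closed squares, and let $[\gamma]_k$ be the union of those that meet $\gamma$. It takes finitely many values $F$, and $\nu([\gamma]_k=F)\le\e^{z|F|}$.

(a) Suppose that the bound fails for each $c=1/k$. Then there are $\gamma_k$, at distance more than $\delta$ from all optimal sets, with $V(\gamma_k)\le v_0+1/k$ and $|[\gamma_k]_k|\ge v_0-\Delta(v_0)-1/k$. Let $F$ be a subsequential Hausdorff limit. The area is upper semicontinuous. The halo area is lower semicontinuous, since it equals the area of the open $1$-neighbourhood. So $|F|\ge v_0-\Delta(v_0)$ and $|F^+|\le v_0$. By Theorem~\ref{t:iso}, $F$ is optimal, which is a contradiction.

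(b) Take squares of diameter less than $\frac12$. Since $\e^{-zL^2}\nu$ is the law of a Poisson process with intensity $z$, the event $\gamma^+=\T$ contributes $[1+o(1)]\e^{(z-\beta)L^2}$. On its complement, $|[\gamma]_k|\le\min\{V(\gamma),L^2-\frac\pi4\}$. So the complement contributes $O(\e^{(z-\beta)(L^2-\pi/4)})$.
\end{proof}

\section{Intermezzo: heuristics for the prefactor}\label{s:heur}

Nothing in this section is used in the proofs. The particles of a droplet of radius $R$ lie inside a curve made of unit arcs that join the boundary particles. Parametrise this curve at constant speed by $u\in[0,2\pi]$, and write its tangent angle as $u+R\xi(u)$. To leading order the curve has weight $\exp(-\frac\lambda2\int\xi^2)$, where $\lambda=zR(R-1)^2$. The resulting model lives on a circle, so its partition function is a trace. It is therefore asymptotic to $\exp(2\pi\sigma\lambda^{1/3})$, with no constant in front.

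On large scales $\sqrt\lambda\,\xi$ looks like white noise. The choice of the starting point and the closing of the curve force three of its Fourier modes to vanish, which gives a factor $(\lambda/2\pi)^{3/2}$. The non-local part of the enclosed area gives a factor $\prod_{k\ge2}(1-k^{-2})=\frac12$. The remaining factors in \eqref{e:dens} are Jacobians.

As a check, put $h=(\kappa-1)\beta=z/\Rc$. At the critical volume, the prefactor in \eqref{e:dens} is $h^{3/2}/(4\pi^2\Rc)$ per unit area. A formal Gaussian integral over the unstable variable $v$ contributes $2\pi\Rc/\sqrt h$. The product is $h/2\pi$, which is Voloshin's universal prefactor for two dimensions \cite{Vo}.

\section{Stochastic geometry: representation as a surface integral}\label{s:geo}

Section~\ref{s:cont} encodes nearly optimal configurations by contours. Section~\ref{s:int} computes the volume density of contours exactly.

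Fix $v_0\in(\pi,L^2)$, an optimal type $w$, and an optimal set $F_0$ of that type, horizontal if $w=0$. Fix also a sufficiently small $\eps>0$. We identify $\R^2$ with $\mathbb C$. The symbols $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2([0,2\pi],\dd u)$, and $\hat f_k=\frac1{2\pi}\int_0^{2\pi}f(u)\e^{-\ii ku}\dd u$.

\subsection{Contours and cores}\label{s:cont}

Let $\Omega=\bigcup_{n\ge1}\Omega_n$, where $\Omega_n$ consists of the sequences $\omega=(u_i,j_i)_{i=1}^n$ with
\[
0\le u_1<\dots<u_n<2\pi,\qquad j_1<\dots<j_n<j_1+2\pi .
\]
Extend them by $(u_{i+n},j_{i+n})=(u_i+2\pi,j_i+2\pi)$. Put $\vartheta_i=u_{i+1}-u_i$, and let $j(u)=j_i$ on $[u_i,u_{i+1})$. Define a periodic function and a measure on $\Omega$ by
\begin{equation}\label{e:M}
\xi(u)=j(u)-u,\qquad M_\lambda(\dd\omega)=\lambda^n\prod_{i=1}^n\vartheta_i\,\dd u_i\,\dd j_i\quad\text{on }\Omega_n .
\end{equation}
A \emph{contour} is a closed curve $\zeta\colon\R/2\pi\Z\to\T$ with
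\begin{equation}\label{e:cont}
\zeta'(u)=r\e^{\ii\theta(u)},\qquad\theta(u)=\rho j(u)-ru=wu+\rho\xi(u),\qquad\rho=r+w .
\end{equation}
We require that $(\rho,\omega)$ is \emph{regular}, meaning that $|\rho-R_w(v_0)|\le\eps$ and $\|\xi\|_\infty\le\eps$. If $w\ne0$, we also require $\int\xi=0$, which fixes the origin of the parameter. A contour has length $2\pi r$. It consists of clockwise arcs of unit circles, and turns left at the \emph{vertices} $p_i=\zeta(u_i)$.

If $w\ne0$, a \emph{core} is the closed set $F$ to the left of a contour. If $w=0$, it is a closed band bounded below by a contour, and above by a contour rotated through $\pi$. In both cases we require that
\[
\cV(F):=|F|+\operatorname{length}(\partial F)+\pi w
\]
is within $\eps$ of $v_0$. The boundary of a core is then $O(\eps)$-close, in position and in direction, to that of a translate of $F_0$. A configuration $\gamma$ \emph{fills} $F$ if it contains all vertices of $F$, lies in $F$, and satisfies $\dH(\gamma,F)\le\eps$.

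The point $\zeta-\ii\e^{\ii\theta}$ is constant between vertices. Therefore the arcs
\begin{equation}\label{e:outer}
\{p_i-\ii\e^{\ii y}\colon\theta(u_i-)\le y\le\theta(u_i)\},\qquad 1\le i\le n,
\end{equation}
join up to a closed curve, which we call the \emph{outer curve} of the contour.

\begin{lemma}\label{l:geo}
{\rm(a)} If $\gamma$ fills $F$, then $\gamma^+=F^+$, this set is bounded by the outer curves, and $V(\gamma)=\cV(F)$. In particular, $\gamma$ fills at most one core.

{\rm(b)} There is a $\delta>0$ such that every $\gamma$ within distance $\delta$ of a translate of $F_0$ fills a core.
\end{lemma}

\begin{proof}
For some $\eps_0>0$, the outward normal segments of $F_0$ of length $1+\eps_0$ are disjoint. Here we use $\frac L\pi+\frac12<\frac L2$. We call these segments, prolonged slightly into $F_0$, the \emph{normals}.

Let $E$ be closed with $\dH(E,F_0)\le\delta$ small, and let $|\dist(x,F_0)-1|\le\delta$. Every point of $E$ nearest to $x$ lies within $O(\sqrt\delta)$ of the foot of the normal through $x$. So $\dist(\cdot,E)$ increases strictly along the normals at such points. Since $|\dist(\cdot,E)-\dist(\cdot,F_0)|\le\delta$, we conclude that
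\begin{equation}\label{e:graph}
\partial E^+=\{\dist(\cdot,E)=1\}\text{ meets every normal exactly once.}
\end{equation}

(a) Translate so that $F$ is close to $F_0$. The arc \eqref{e:outer} has direction $\e^{\ii y}$. Hence the outer curves are $O(\eps)$-close to $\partial F_0^+$ in position and direction, and meet every normal exactly once. Let $\dist(x,F)=1$, with nearest point $p$. Then $x-p$ is the outward normal of $F$ at $p$ or, at a vertex, lies between the two outward normals. So $x$ is on an outer curve. By \eqref{e:graph}, the outer curves make up $\partial F^+$.

Each point of an outer curve is at distance $1$ from a vertex, and so at distance exactly $1$ from $\gamma$. Now \eqref{e:graph} for $E=\gamma$ gives $\gamma^+=F^+$. The vertices are the centres of the arcs of $\partial\gamma^+$, so $\gamma$ determines $F$.

The unit segment from $\zeta$ to $\zeta-\ii\e^{\ii\theta}$ rotates alternately about its outer end, by a total angle $2\pi r$, and about its inner end, by a total angle $2\pi\rho$. By Green's formula, the area between the two curves is the total area $\pi r+\pi\rho=2\pi r+\pi w$ of the swept sectors. This gives $|F^+|=\cV(F)$.

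(b) By \eqref{e:graph}, each component of $\partial\gamma^+$ is a closed curve close to a component of $\partial F_0^+$. Traverse it with the halo on the left. It consists of anticlockwise unit arcs with centres $p_1,\dots,p_n\in\gamma$, and turns right at the cusp $y_i$ between the arcs around $p_i$ and $p_{i+1}$. Join $p_i$ to $p_{i+1}$ by the short unit arc centred at $y_i$.

The new curve consists of clockwise unit arcs and turns left at each $p_i$. By the statement on nearest points, it is $O(\sqrt\delta)$-close to a component of $\partial F_0$ in position and direction, and it goes round once. Its constant speed parametrisation thus has the form \eqref{e:cont}, up to the rotation of the upper curve when $w=0$, with $|\rho-R_w(v_0)|+\|\xi\|_\infty=O(\sqrt\delta)$. For small $\delta$ we obtain a core $F$ with $\dH(\gamma,F)\le\eps$. A particle outside $F$ would be reached from one of the new arcs by moving a distance $O(\sqrt\delta)$ outwards along a normal. It would then lie in the open unit disk around some $y_i$, which is impossible because $\dist(y_i,\gamma)=1$.
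\end{proof}

Give the contours with $n$ cyclically ordered vertices the measure $\frac{z^n}n\dd p_1\cdots\dd p_n$. Let $\mathsf m$ be the induced measure on cores, using the product of two copies if $w=0$. Given the core $F$, the other particles have total $\nu$-mass $\e^{z|F|}$. They are $\eps$-dense in $F$ except for a fraction $O(\e^{-c\beta})$ of this mass. By Lemma~\ref{l:geo}(a), uniformly over measurable sets $\mathcal A$ of cores,
\begin{equation}\label{e:mecke}
\nu(\gamma\text{ fills a core in }\mathcal A)=[1+O(\e^{-c\beta})]\int_{\mathcal A}\e^{z|F|}\,\mathsf m(\dd F).
\end{equation}

\subsection{Integration over contours}\label{s:int}

For a smooth map $f$ with surjective differential, $\delta(f)\,\dd x$ denotes surface measure on $\{f=0\}$ divided by the Jacobian of $f$. The usual rules for changing variables and the order of integration follow from the coarea formula \cite[3.2.22]{Fe}. Surjectivity for the maps below is checked in Step 1 of the proof of Proposition~\ref{p:key}.

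Let $J$ be a closed interval around $v_0$ on which $|v-v_0|\le\eps$ and $|R_w(v)-R_w(v_0)|\le\eps/2$. For $v\in J$ write $R=R_w(v)$. Put $\eta=\rho\xi$, and let $c_k$ be the Fourier coefficients of $\e^{\ii\eta}$. Let $e_0=1/\sqrt{2\pi}$, $e_1=\cos/\sqrt\pi$ and $e_2=\sin/\sqrt\pi$.

If $w=\pm1$, set $d=3$ and
\begin{gather*}
f_0=\langle\xi,e_0\rangle,\qquad f_1+\ii wf_2=\frac1{\ii\rho\sqrt\pi}\int_0^{2\pi}\e^{\ii wu}(\e^{\ii\eta}-1)\,\dd u,\\
X=\frac{r^2}{\rho+R}\sum_{k\ne-w}\frac k{k+w}|c_k|^2,\qquad\mathsf a(\rho)=\frac{(2\pi)^{3/2}L^2}{\pi^2r^3\rho^3(\rho+R)} .
\end{gather*}
If $w=0$, set $d=1$ and
\[
f_0=\frac1\rho\langle\sin\eta,e_0\rangle,\qquad X=\frac\rho{2\pi}\int_0^{2\pi}(1-\cos\eta)\,\dd u,\qquad\mathsf a(\rho)=\frac L{(2\pi)^{3/2}\rho^3}.
\]
In both cases put $\mathbf f=(f_0,\dots,f_{d-1},\rho-R-X)\in\R^{d+1}$ and $S=\prod_i\sin(r\vartheta_i)/(r\vartheta_i)$. Define
\[
\mathsf Q_v(\dd\rho,\dd\omega)=\mathsf a(\rho)\,S\,\e^{-2\pi zX}\,\one_{\{(\rho,\omega)\text{ regular}\}}\,\delta(\mathbf f)\,\dd\rho\,M_{z\rho r^2}(\dd\omega),
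\]
and let $\cI(v)$ be its total mass.

\begin{proposition}[Representation as a surface integral]\label{p:rep}
Under $\e^{z|F|}\mathsf m(\dd F)$, the variable $\cV(F)$ has a density on $J$. It equals $\e^{z(v-\Delta_w(v))}\cI(v)$ if $w=\pm1$, and $\e^{z(v-\Delta_0)}\cI(v)^2$ if $w=0$. If $w=\pm1$, the law of $(\rho,\omega)$ given $\cV=v$ is $\mathsf Q_v/\cI(v)$.
\end{proposition}

\begin{proof}
{\bf 1. Coordinates.} The $i$-th arc has length $\varphi_i=r\vartheta_i$. Its chord is $2\sin(\varphi_i/2)\e^{\ii m_i}$, where $m_i=\rho j_i-\frac r2(u_i+u_{i+1})$. Lebesgue measure for the chord is $\sin\varphi_i\,\dd\varphi_i\,\dd m_i$. The chords add up to $\int\zeta'$, which must equal $L_w$, where $L_{\pm}=0$ and $L_0=L$. So the contour measure is
\[
\dd p_1\;\delta\Bigl(\int\zeta'-L_w\Bigr)\,\frac{z^n}n\prod_i\sin\varphi_i\,\dd\varphi_i\,\dd m_i .
\]
Since $\sum_i\varphi_i=2\pi r$, we have
\begin{equation}\label{e:jac}
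\dd u_1\,z^n\prod_i\sin\varphi_i\,\dd\varphi_i\,\dd m_i=\frac{2\pi}r\,\dd r\;S\,(z\rho r^2)^n\prod_i\vartheta_i\,\dd u_i\,\dd j_i .
\end{equation}
It remains to introduce the extra variable $u_1$. If $w=0$, nothing depends on it, and we insert $1=\frac1{2\pi}\int_0^{2\pi}\dd u_1$. If $w\ne0$, then $\partial\hat\eta_0/\partial u_1=-w$ at fixed $(\varphi_i,m_i)_i$, and we insert $1=\int\dd u_1\,\delta(\hat\eta_0)$. Adding $2\pi$ to all $u_i$ and $j_i$ adds $2\pi w$ to all $m_i$. So we may replace the restriction $m_1\in[0,2\pi)$ by $u_1\in[0,2\pi)$. In both cases, cyclic relabelling turns the factor $1/n$ into the restriction $u_n<2\pi$. The right side of \eqref{e:jac} then becomes $\frac{2\pi}rS\,\dd\rho\,M_{z\rho r^2}(\dd\omega)$.

\medskip\noindent{\bf 2. The case $w=\pm1$.} The integral over $p_1$ gives $L^2$. Moreover,
\[
\delta(\hat\eta_0)=\frac{\sqrt{2\pi}}\rho\,\delta(f_0),\qquad\delta\Bigl(\int\zeta'\Bigr)=\frac{\delta(f_1)\delta(f_2)}{\pi r^2\rho^2}.
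\]
We have $\zeta'=r\sum_kc_k\e^{\ii(k+w)u}$, with $c_{-w}=0$ and $\sum_k|c_k|^2=1$. The area enclosed by $\zeta$ is therefore
\[
\pi r^2\sum_{k\ne-w}\frac{w}{k+w}|c_k|^2=\pi r^2-\pi(\rho+R)X .
\]
It follows that $\cV-v=w\pi(\rho+R)(\rho-R-X)$. On $\{\cV=v\}$ we have $|F|=v-2\pi r-\pi w=v-\Delta_w(v)-2\pi X$. Multiplying the factors gives the claim.

\medskip\noindent{\bf 3. The case $w=0$.} For each contour, the horizontal coordinate of $p_1$ gives a factor $L$, and
\[
\int\zeta'-L=2\pi(\rho-R-X)+\ii\sqrt{2\pi}\,\rho^2f_0 .
\]
Together with Step 1 this produces $\mathsf a(\rho)$. Replace the vertical coordinates of the two first vertices by the mean heights $h,h'$ of the contours, so that $|F|=L(h'-h)$. Then $\int\dd h\,\dd h'\,\delta(\cV-v)=1$. On $\{\cV=v\}$ we have $|F|=v-2L-2\pi X-2\pi X'$, where $X,X'$ belong to the two contours. So the integral factorises.
\end{proof}

\section{Asymptotics of surface integrals I: the interface model}\label{s:prep}

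For $\lambda\to\infty$, put $T=2\pi\lambda^{1/3}$ and
\[
Z_\lambda=\int_\Omega\e^{-\frac\lambda2\|\xi\|^2}\dd M_\lambda,\qquad\dd\PP_\lambda=Z_\lambda^{-1}\e^{-\frac\lambda2\|\xi\|^2}\dd M_\lambda .
\]
This is the effective interface model of \cite[Section 3.5]{dHJKP}, written in terms of slopes and without the background potential and the closing constraint. Section~\ref{s:apriori} gives a priori estimates, Section~\ref{s:transfer} computes $Z_\lambda$, and Section~\ref{s:gauss} shows that $\sqrt\lambda\,\xi$ converges to white noise.

\subsection{A priori estimates}\label{s:apriori}

Put $a_i=-\lambda^{1/3}\xi(u_i)$, $b_i=-\lambda^{1/3}\xi(u_{i+1}-)$ and $x_i=b_i-a_i=\lambda^{1/3}\vartheta_i$. Then $\frac\lambda2\|\xi\|^2=\sum_iE_i$, where
\[
E_i=\frac{b_i^3-a_i^3}6=\frac{x_i}2\Bigl(\frac{a_i+b_i}2\Bigr)^2+\frac{x_i^3}{24}.
\]
The condition $j_i<j_{i+1}$ becomes $a_{i+1}<b_i$. For cyclically symmetric functions of $(a_i,b_i)_{i=1}^n$, integration with respect to $M_\lambda$ is the same as integration with respect to
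\begin{equation}\label{e:scaled}
\frac Tn\,\delta\Bigl(\sum_ix_i-T\Bigr)\prod_{i=1}^n(x_i)_+\,\one_{\{a_{i+1}<b_i\}}\,\dd a_i\,\dd b_i,\qquad a_{n+1}=a_1 .
\end{equation}
For $B>0$, let $\cE_B=\{n+\lambda\|\xi\|^2\le B\lambda^{1/3}\}$.

\begin{lemma}\label{l:apriori}
For every $c>0$ there is a $B$ such that $\int_{\Omega\setminus\cE_B}2^n\e^{-c\lambda\|\xi\|^2}\dd M_\lambda\le\e^{-T}$ for large $\lambda$.
\end{lemma}

\begin{proof}
By Markov's inequality it suffices to show that $\int(2\e)^n\e^{-c\sum_iE_i}\dd M_\lambda\le\e^{O(T)}$. In \eqref{e:scaled}, drop the indicators and insert $1=\e^{s(T-\sum_ix_i)}$. Integration over the midpoints $\frac12(a_i+b_i)$ leaves the weight $2\e\sqrt{2\pi x_i/c}\,\e^{-sx_i}$, at most, for each $i$. This function is bounded, and its integral is below $\frac12$ for large $s$. Use the delta function to remove $x_1$, and sum over $n$.
\end{proof}

The function $\xi(u)+u$ is non-decreasing. So for each $u$ and $\ell>0$, one of the two intervals $I$ of length $\ell$ with endpoint $u$ satisfies
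\begin{equation}\label{e:sup}
\int_I\xi^2\ge\tfrac13\min\{|\xi(u)|,\ell\}^3 .
\end{equation}
In particular,
\begin{equation}\label{e:EB}
n=O(\lambda^{1/3}),\qquad\|\xi\|=O(\lambda^{-1/3}),\qquad\|\xi\|_\infty=O(\lambda^{-2/9})\qquad\text{on }\cE_B .
\end{equation}

\subsection{The transfer operator and the quartic oscillator}\label{s:transfer}

For $s\in\mathbb C$ define
\[
q_s(a,b)=(b-a)_+\,\e^{-s(b-a)-(b^3-a^3)/6},\qquad K_s(b,b')=\int_{-\infty}^{b'}q_s(a,b)\,\dd a .
\]
Let $(K_sf)(b)=\int K_s(b,b')f(b')\dd b'$, acting on $\cH=L^2(\R,(1+b^2)\dd b)\subset L^1(\R)$.

For $x=b-a>0$ we have $\frac16(b^3-a^3)=\frac x2(b^2-bx+\frac13x^2)\ge cx(b^2+x^2)$. So, for bounded real $s$, the function $x\mapsto q_s(b-x,b)$ and its derivative are $O(\e^{-c'x(1+b^2)})$. An integration by parts gives
\begin{equation}\label{e:Kbound}
|K_s(b,b')|\le\frac{C}{(1+b^2)(1+|\im s|)}\qquad\text{for bounded }\re s .
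\end{equation}
Thus $s\mapsto K_s$ is entire, with values in the Hilbert-Schmidt operators on $\cH$. In vertical strips, the Hilbert-Schmidt norm of $K_s$ is $O(1/|\im s|)$. By Cauchy's estimate, so is that of $K_s'=\partial_sK_s$.

We use Jentzsch's theorem \cite[Theorem V.6.6]{Sch}. For a compact operator on an $L^2$-space with a strictly positive kernel, the spectral radius is a positive and algebraically simple eigenvalue. It has strictly positive left and right eigenfunctions, and all other eigenvalues have smaller modulus. For real $s$, let $\Lambda(s)$ be this eigenvalue of $K_s$. Since $K'_s$ has a negative kernel, first-order perturbation theory gives $\Lambda'(s)<0$.

\begin{lemma}\label{l:eig}
$\Lambda(\sigma)=1$.
\end{lemma}

\begin{proof}
It suffices to find a positive $f\in\cH$ with $K_\sigma f=f$, as one sees by pairing with the left eigenfunction. Put $U(b)=\frac16b^3+\sigma b$. The ground state $\psi$ of \eqref{e:osc} at $s=\sigma$ is a positive Schwartz function with $\psi''=(\frac14U'^2+\frac32U'')\psi$. Define
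\[
y(b)=\int_{-\infty}^b\e^{U/2}\psi,\qquad g=U'y-y',\qquad f=\e^{-U}g=-(\e^{-U}y)' .
\]
The equation for $\psi$ is equivalent to $y'''=U'y''+2U''y'$. Since $U'''=1$,
\[
g''=y+2U''y'+U'y''-y'''=y .
\]
The functions $y,g,g'$ decay faster than exponentially at $-\infty$. Hence $g(b)=\int_{-\infty}^b(b-a)y(a)\dd a>0$, and $f>0$. As $\e^{-U}y\to0$ at $+\infty$, we have $\int_a^\infty f=\e^{-U(a)}y(a)$. Because $q_\sigma(a,b)=(b-a)_+\e^{U(a)-U(b)}$, it follows that
\[
(K_\sigma f)(b)=\int q_\sigma(a,b)\,\e^{-U(a)}y(a)\,\dd a=\e^{-U(b)}g(b)=f(b).
\]

It remains to show that $f\in\cH$. The function $\bar\psi=(U'-1)\e^{U/2}$ satisfies
\[
-\bar\psi''+\bigl(\tfrac14U'^2+\tfrac32U''\bigr)\bar\psi=-(1+b)\e^{U/2}.
\]
On a half-line $b\le-b_0$, the right side, the potential and $\bar\psi$ are all positive. The maximum principle gives $\psi\le C\bar\psi$ there, and so $y\le C\int_{-\infty}^bU'\e^U=C\e^U$. Thus $f\in L^1(\R)$. Now $f=K_\sigma f$ and \eqref{e:Kbound} give $f\in\cH$.
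\end{proof}

\begin{proposition}[Partition function]\label{p:Z}
There is a $c>0$ such that $Z_\lambda=\e^{\sigma T}[1+O(\e^{-cT})]$.
\end{proposition}

\begin{proof}
The term $n=1$ equals $T\sqrt{2\pi T}\e^{-T^3/24}$ and is negligible. Let $\widetilde Z(T)$ be the sum of the other terms. It is continuous in $T$, by \eqref{e:M} and dominated convergence. In \eqref{e:scaled}, cyclic symmetry allows us to replace $T/n$ by $x_1$. Therefore
\[
\int_0^\infty\e^{-sT}\widetilde Z(T)\,\dd T=-\sum_{n\ge2}\Tr\bigl(K_s'K_s^{n-1}\bigr)=-\Tr\bigl(K_s'K_s(1-K_s)^{-1}\bigr)
\]
for real $s>\sigma$, and hence for $\re s>\sigma$. By the analytic Fredholm theorem, the right side is meromorphic on $\mathbb C$. In vertical strips it is $O(|\im s|^{-2})$ as $|\im s|\to\infty$.

If $\re s\ge\sigma$ and $s\ne\sigma$, then $|K_s(b,b')|<K_\sigma(b,b')$ everywhere. A non-zero solution of $K_sf=f$ would satisfy $|f|<K_\sigma|f|$. Pairing with the left eigenfunction of $K_\sigma$ shows that this is impossible. So, for some $c>0$, the only pole with $\re s\ge\sigma-c$ is $\sigma$. Near that point the transform equals
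\[
-\frac{\Lambda'(s)\Lambda(s)}{1-\Lambda(s)}+O(1)=\frac1{s-\sigma}+O(1).
\]
Invert the Laplace transform and move the contour to $\re s=\sigma-c$.
\end{proof}

\begin{remark}\label{r:op}
The operator $\mathbf K_{p,0}$ of \cite{dHJKP} gives a step $(x,y)$ the weight $\exp(px-\frac{x^3}{24}-\frac{y^2}{2x})\,\dd x\,\dd y$. It imposes $\frac{y_2}{x_2}-\frac{y_1}{x_1}<\frac{x_1+x_2}2$ on consecutive steps. With $x=b-a$ and $y=\frac12(b^2-a^2)$, these become $q_{-p}(a,b)\,\dd a\,\dd b$ and $a_2<b_1$. So the Hilbert-Schmidt operators $\mathbf K_{p,0}$ and $K_{-p}$ have the same traces of all powers $n\ge2$, and hence the same non-zero spectrum. The principal eigenvalue of $\mathbf K_{p,0}$ is therefore $\Lambda(-p)$, as used in Remark~\ref{r:conj}.
\end{remark}

\subsection{Convergence to white noise}\label{s:gauss}

By Lemma~\ref{l:apriori} and Proposition~\ref{p:Z}, we can fix $B$ with $\PP_\lambda(\cE_B)\to1$. We need a local version of this fact. Put $\ell=\lambda^{-1/4}$. Let $\cG$ be the part of $\cE_B$ on which every interval $I$ of length $\ell$ satisfies
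\begin{equation}\label{e:local}
\#\{i\colon u_i\in I\}+\lambda\int_I\xi^2\le B'\lambda^{1/12}.
\end{equation}
By \eqref{e:sup},
\begin{equation}\label{e:supG}
\|\xi\|_\infty=O(\lambda^{-11/36})=o(\ell)\qquad\text{on }\cG .
\end{equation}

\begin{lemma}\label{l:local}
If $B'$ is large enough, then $\PP_\lambda(\cG)\to1$.
\end{lemma}

\begin{proof}
On $\cE_B$ all $\vartheta_i$ are $o(1)$. So an interval $I$ that violates \eqref{e:local} meets $m<n$ consecutive intervals $[u_i,u_{i+1})$. At the cost of a factor $n$ in \eqref{e:scaled}, we label them $1,\dots,m$. Then $\sum_{i\le m}(1+2E_i)>B'\lambda^{1/12}$ and $\sum_{1<i<m}x_i\le\lambda^{1/12}$. For $s>0$, the indicator of this event is at most
\[
\e^{(s-B'/4)\lambda^{1/12}}\prod_{i\le m}\e^{1/4+E_i/2}\prod_{1<i<m}\e^{-sx_i}.
\]
By Proposition~\ref{p:Z}, $Z_\lambda^{-1}\le2\prod_i\e^{-\sigma x_i}$. Drop all order constraints that involve an index $i\le m$. After integration over its midpoint, such an index has weight $\e^{1/4}\sqrt{4\pi x}\,\e^{-\sigma x-x^3/48}$, which is bounded and integrable. For $1<i<m$ there is the extra factor $\e^{-sx}$, and we fix $s$ so that the integral is at most $\frac12$. We use the delta function to remove $x_1$.

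The indices $i>m$ contribute $\int K_\sigma^{n-m-1}k\,\dd b$, where $k=K_\sigma(\cdot,\infty)\in\cH$. This is bounded uniformly in $n-m$, by Lemma~\ref{l:eig} and Jentzsch's theorem. Summing over $m$ and over $n=O(T)$ gives $\PP_\lambda(\cE_B\setminus\cG)\le CT^2\e^{(s-B'/4)\lambda^{1/12}}$.
\end{proof}

Let $g$ be $2\pi$-periodic and Lipschitz, with $\|g'\|_\infty<1$. Let $\Theta_g$ replace each $j_i$ by $j_i+g(j_i)$ and keep the $u_i$. This is a bijection of each $\Omega_n$. It has Jacobian $\prod_i(1+g'(j_i))$ and sends $\xi$ to $\xi+g\circ j$. Hence, for every event $\mathcal A$,
\begin{equation}\label{e:CM}
\PP_\lambda(\Theta_g\mathcal A)=\E_\lambda[W_g\one_{\mathcal A}],\qquad W_g=\prod_i(1+g'(j_i))\,\e^{-\lambda\langle\xi,g\circ j\rangle-\frac\lambda2\|g\circ j\|^2}.
\end{equation}
We will repeatedly use that $|g\circ j-g|\le\|g'\|_\infty|\xi|$.

\begin{proposition}[Invariance principle]\label{p:BM}
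Under $\PP_\lambda$, the process $H(u)=\sqrt\lambda\int_0^u\xi$ converges in law in $C[0,2\pi]$ to standard Brownian motion.
\end{proposition}

\begin{proof}
{\bf 1. Identification of the limit.} Let $\phi$ be smooth and periodic, and take $g=\lambda^{-1/2}\phi$. By \eqref{e:EB}, on $\cE_{2B}$ we have
\[
\log W_g=-\sqrt\lambda\langle\xi,\phi\rangle-\tfrac12\|\phi\|^2+O(\lambda^{-1/6}).
\]
Also $\Theta_g\cE_{2B}\supset\cE_B$ for large $\lambda$. So \eqref{e:CM} gives $\E_\lambda[\e^{-\sqrt\lambda\langle\xi,\phi\rangle}\one_{\cE_{2B}}]\to\e^{\|\phi\|^2/2}$. Applying this to all multiples of $\phi$, we see that $\int\phi\,\dd H$ is asymptotically centred normal with variance $\|\phi\|^2$. This determines every limit point.

\medskip\noindent{\bf 2. Tightness.} On $\cG$, the Cauchy-Schwarz inequality and \eqref{e:local} give
\begin{equation}\label{e:short}
\sqrt\lambda\int_u^{u+h}|\xi|\le(B'h\lambda^{1/12})^{1/2}\le Ch^{1/3},\qquad h\le\ell .
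\end{equation}
For $\ell\le h\le\pi$, let $\phi$ equal $1$ on $[u,u+h]$, vanish outside $[u-\ell,u+h+\ell]$ on the circle, and be linear in between. Take $g=\pm(\lambda h)^{-1/2}\phi$, so that $\|g'\|_\infty\le\lambda^{-1/8}$. By \eqref{e:supG}, on $\cG$ the functions $g'\circ j$ and $g\circ j-g$ vanish outside two intervals of length $3\ell$, and $\lambda\|g\circ j\|^2\le5$. By \eqref{e:local},
\[
\log W_g\ge-\lambda\langle\xi,g\rangle-\tfrac52-O(\lambda^{1/12-1/8})\qquad\text{on }\cG .
\]
Since $\E_\lambda W_g=1$, we obtain $\E_\lambda[\exp(\sqrt{\lambda/h}\,|\langle\xi,\phi\rangle|)\one_\cG]\le C$. By \eqref{e:short}, $\sqrt\lambda\langle\xi,\phi\rangle$ differs from $H(u+h)-H(u)$ by $O(\ell^{1/3})$. Altogether,
\[
\E_\lambda\bigl[|H(u+h)-H(u)|^6\one_\cG\bigr]\le Ch^2\qquad\text{for all }h\le\pi .
\]
Kolmogorov's criterion and Lemma~\ref{l:local} give tightness.
\end{proof}

\section{Asymptotics of surface integrals II: proof of the main results}\label{s:proof}

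Section~\ref{s:key} evaluates the surface integral. Sections~\ref{s:pfmain} and~\ref{s:pfclt} deduce the main results.

\subsection{Evaluation of the surface integral}\label{s:key}

We return to the setting of Section~\ref{s:int} and choose
\[
\lambda=zR(R-w)^2 .
\]
All estimates are uniform in $v\in J$.

\begin{proposition}[Sharp asymptotics of the surface integral]\label{p:key}
As $\beta\to\infty$,
\[
\cI(v)=[1+o(1)]\;2^{-|w|}\,\mathsf a(R)\,(\lambda/2\pi)^{d/2}\,\e^{\sigma T}.
\]
If $w=\pm1$, then under $\mathsf Q_v/\cI(v)$ the bounds $|\rho-R|+\|\xi\|^2=O(\lambda^{-2/3})$ and $\|\xi\|_\infty=O(\lambda^{-11/36})$ hold with probability tending to one. Moreover, in $C[0,2\pi]$,
\begin{equation}\label{e:Hlim}
H(u)\Longrightarrow\sum_{k\ge2}\sqrt{\frac{1-k^{-2}}\pi}\int_0^u(A_k\cos ks+A_k^*\sin ks)\,\dd s .
\end{equation}
\end{proposition}

\begin{proof}
{\bf 1. The constraints are nearly linear.} For $t\in\R^d$ put $g_t=\sum_{k<d}t_ke_k$. Let $\tilde\omega\in\Omega$ satisfy $\|\tilde\xi\|_\infty\le2\eps$, and put $\omega=\Theta_{g_t}\tilde\omega$. Then
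\begin{equation}\label{e:shift}
\xi=\tilde\xi+g_t+O(|t||\tilde\xi|),\qquad\partial_{t_k}\xi=e_k+O(|\tilde\xi|).
\end{equation}
The definitions give
\begin{equation}\label{e:flin}
f_k=\langle\xi,e_k\rangle+O(\|\xi\|^2),\qquad X=O(\|\xi\|^2).
\end{equation}
Indeed, up to a smooth function of $\rho$, $X$ is a bounded quadratic form in $\e^{\ii\eta}-1\in L^2$. Differentiating the definitions, we see that the map
\[
\mathbf F(t,\rho)=\mathbf f(\rho,\Theta_{g_t}\tilde\omega),\qquad|t|\le\eps,\quad|\rho-R_w(v_0)|\le\eps,
\]
has differential $\mathbf F'=\mathrm{Id}+O(\|\tilde\xi\|_\infty+|t|)$. In particular, the differential of $\mathbf f$ is surjective at regular points, and $\mathbf F$ has at most one zero. If $|\mathbf F(0,R)|\le\eps/4$, then the contraction principle provides a zero within distance $2|\mathbf F(0,R)|$ of $(0,R)$.

\medskip\noindent{\bf 2. Removal of the constraints.} Consider the probability density
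\[
N_\lambda\,\e^{-\lambda|t|^2/2}\,\one_{\{|t|\le\lambda^{-2/5}\}},\qquad N_\lambda=[1+o(1)](\lambda/2\pi)^{d/2}.
\]
Substitute $\omega=\Theta_{g_t}\tilde\omega$ in $\mathsf Q_v$, average over $t$ with this density, and integrate over $(t,\rho)$ first. For bounded $\Phi$ this gives the identity
\begin{equation}\label{e:FP}
\int\Phi\,\dd\mathsf Q_v=N_\lambda Z_\lambda\,\E_\lambda\bigl[Y\,\Phi(\rho,\omega)\bigr].
\end{equation}
Here $\tilde\omega$ has law $\PP_\lambda$, the pair $(t,\rho)$ is the zero of $\mathbf F$, and
\[
Y=\frac{\mathsf a(\rho)\,S}{|\det\mathbf F'|}\Bigl(\frac{z\rho r^2}\lambda\Bigr)^{n}\prod_i\bigl(1+g_t'(\tilde\jmath_i)\bigr)\,\exp\Bigl(\frac\lambda2\|\tilde\xi\|^2-\frac\lambda2|t|^2-2\pi zX\Bigr).
\]
We set $Y=0$ unless the zero exists, $|t|\le\lambda^{-2/5}$, and $(\rho,\omega)$ is regular. These three conditions hold with probability tending to one. Indeed, $\mathbf F(0,R)=O(\lambda^{-1/2}\|\tilde H\|_\infty+\lambda^{-2/3})$ on $\cE_B$ by \eqref{e:flin}, and Step 1, \eqref{e:EB} and Proposition~\ref{p:BM} apply.

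\medskip\noindent{\bf 3. Discarding the complement of $\cE_B$.} Suppose $Y\ne0$. We claim that $X\ge c\|\xi\|^2$. This is clear for $w=0$. For $w=\pm1$ we have $\frac k{k+w}\ge\frac12$ when $k\ne0,-w$. Since $c_{-w}=0$, $\int\eta=0$ and $\|\eta\|_\infty$ is small,
\[
\sum_{k\ne0,-w}|c_k|^2=1-|c_0|^2=\frac1{4\pi^2}\iint\bigl[1-\cos(\eta(u)-\eta(u'))\bigr]\dd u\,\dd u'\ge c\|\eta\|^2 .
\]
This proves the claim. Also $0<S\le1$ and $\|\tilde\xi\|\le\|\xi\|+C|t|$. For small $\eps$ we therefore have $Y\e^{-\frac\lambda2\|\tilde\xi\|^2}\le C2^n\e^{-c'\lambda\|\tilde\xi\|^2}$. By Lemma~\ref{l:apriori}, $\E_\lambda[Y\one_{\Omega\setminus\cE_B}]\to0$ if $B$ is large enough.

\medskip\noindent{\bf 4. Expansion on $\cE_B$.} Let $\tilde\omega\in\cE_B$ and $Y\ne0$. Then \eqref{e:EB} holds for both $\tilde\xi$ and $\xi$, and $\rho-R=X=O(\lambda^{-2/3})$. The quantities $n|\rho-R|$, $n|t|$ and
\[
\sum_i\vartheta_i^2\le\Bigl(2\pi\sum_i\vartheta_i^3\Bigr)^{1/2}\le C\|\xi\|
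\]
all tend to zero. So the factors in front of the exponential in $Y$ have product $\mathsf a(R)+o(1)$.

Since $f_k=0$, \eqref{e:flin} gives $\langle\xi,g_t\rangle=O(|t|\|\xi\|^2)$. By \eqref{e:shift},
\begin{equation}\label{e:pyth}
\lambda\|\tilde\xi\|^2=\lambda\|\xi\|^2+\lambda|t|^2+O(\lambda^{-1/15}).
\end{equation}
If $w=0$, then $2\pi zX=\frac\lambda2\|\xi\|^2+O(\lambda^{-1/9})$. Hence $Y=\mathsf a(R)+o(1)$, and Proposition~\ref{p:Z} completes the proof.

Let $w=\pm1$. Write $\e^{\ii\eta}=1+\ii\eta+\chi$, where $|\chi|\le\frac12\eta^2$. Then $\|\chi\|=O(\lambda^{-5/9})$ and $\sup_k|\hat\chi_k|=O(\lambda^{-2/3})$. We have
\begin{equation}\label{e:split}
\sum_{k\ne-w}\frac k{k+w}|c_k|^2=1-|c_0|^2-\sum_{k\ne0,-w}\frac w{k+w}\,|\ii\hat\eta_k+\hat\chi_k|^2 .
\end{equation}
The double integral in Step 3 gives $1-|c_0|^2=\frac1{2\pi}\|\eta\|^2+O(\lambda^{-10/9})$. In the last sum, the terms $|\hat\chi_k|^2$ contribute $O(\lambda^{-10/9})$. Because $H$ is periodic, $\sqrt\lambda\,\hat\xi_k=\ii k\hat H_k$. Two applications of the Cauchy-Schwarz inequality then bound the cross terms by a constant times
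\[
\sum_{k\ne0}\frac{|\hat\xi_k||\hat\chi_k|}{|k|}\le C\min\Bigl\{\|\xi\|\sup_k|\hat\chi_k|,\ \lambda^{-1/2}\|H\|_\infty\|\chi\|\Bigr\}\le\frac {C'}\lambda\min\{1,\lambda^{-1/18}\|H\|_\infty\}.
\]
For the terms $|\hat\eta_k|^2$, note that $\hat\eta_{\pm1}=O(\lambda^{-2/3})$ by \eqref{e:flin}. For $|k|\ge2$ we pair $k$ with $-k$, using $|\hat\eta_k|=|\hat\eta_{-k}|$ and $-\frac w{w+k}-\frac w{w-k}=\frac2{k^2-1}$. Multiplying \eqref{e:split} by $2\pi zr^2/(\rho+R)$, we arrive at
\[
2\pi zX=\frac\lambda2\|\xi\|^2+\mathcal Q(H)+O\bigl(\min\{1,\lambda^{-1/18}\|H\|_\infty\}\bigr)+o(1),\qquad\mathcal Q(H)=\pi\sum_{|k|\ge2}\frac{k^2|\hat H_k|^2}{k^2-1}.
\]
The functional $\mathcal Q$ is continuous on $C[0,2\pi]$ and \emph{non-negative}. By \eqref{e:pyth}, $Y$ is therefore uniformly bounded on $\cE_B$. Moreover, $Y=\mathsf a(R)\e^{-\mathcal Q(H)}+o(1)$ as long as $\|H\|_\infty$ is bounded.

\medskip\noindent{\bf 5. Conclusion.} By \eqref{e:shift} and \eqref{e:flin},
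\[
\sqrt\lambda\,t_k=-\int e_k\,\dd\tilde H+o(1),\qquad H(u)=\tilde H(u)+\sqrt\lambda\int_0^ug_t+o(1),
\]
uniformly in $u$. By Proposition~\ref{p:BM}, $H$ converges under $\PP_\lambda$ to
\[
H_\infty(u)=\frac1{\sqrt\pi}\sum_{k\ge2}\int_0^u(A_k\cos ks+A_k^*\sin ks)\,\dd s,\qquad\text{for which}\qquad\mathcal Q(H_\infty)=\frac12\sum_{k\ge2}\frac{A_k^2+A_k^{*2}}{k^2-1}.
\]
Bounded convergence gives
\[
\E_\lambda[Y]/\mathsf a(R)\to\E\,\e^{-\mathcal Q(H_\infty)}=\prod_{k\ge2}(1-k^{-2})=\tfrac12 .
\]
With \eqref{e:FP} and Proposition~\ref{p:Z}, this proves the formula for $\cI(v)$. Tilting by $\e^{-\mathcal Q}$ changes the variance of $A_k$ and $A_k^*$ to $1-k^{-2}$. So \eqref{e:FP}, applied to bounded continuous functions of $H$, gives \eqref{e:Hlim}. The remaining bounds follow from Step 4, Lemma~\ref{l:local} and \eqref{e:supG}.
\end{proof}

\subsection{Proof of the local limit theorem}\label{s:pfmain}

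\begin{proof}[Proof of Theorem~\ref{t:main}]
The prefactor in Proposition~\ref{p:key} equals
\[
\frac{L^2\lambda^{3/2}}{4\pi^2(R-w)^3R^4}=\frac{L^2z^{3/2}}{4\pi^2R^{5/2}}\quad\text{if }w=\pm1,\qquad\qquad\sqrt{\frac z{2\pi L}}\quad\text{if }w=0 .
\]
For $w=0$ we have $T=Lz^{1/3}$, the integral is squared, and there are two directions for the strip. These are the constants in \eqref{e:dens}.

Fix $v_0\in[v',v'']$ and put $I=\min_wI_w(v_0)$. Apply Section~\ref{s:geo} to each optimal type and direction. For small $\eps$, the corresponding events that $\gamma$ fills a core are disjoint. By Lemma~\ref{l:geo}(b), all other configurations are covered by Lemma~\ref{l:coarse}(a). Combine \eqref{e:mecke}, Propositions~\ref{p:rep} and~\ref{p:key}, and Lemma~\ref{l:coarse}(b). We find a $c_0>0$ such that, for all sufficiently short $J$ and uniformly in $A\subset J$,
\begin{equation}\label{e:final}
\mu_\beta(V\in A)=[1+o(1)]\sum_{w\text{ optimal for }v_0}\int_AD_{\beta,w}(v)\,\dd v+O\bigl(\e^{-\beta(I+c_0)}\bigr).
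\end{equation}
Shrink $J$ so that, on $J$, the other terms of $D_\beta$ are exponentially smaller than the optimal ones and $D_\beta\ge\e^{-\beta(I+c_0/2)}$. The theorem then holds for $A\subset J$ of length at least $\e^{-\beta c_0/4}$. Finally, cover $[v',v'']$ by the interiors of finitely many such $J$. A short interval $A$ lies in one of them. A longer one can be cut into pieces that do, with lengths bounded from below.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:crit}]
Only $w=+1$ is optimal near $v_{\mathrm c}=\pi\Rc^2$. We have $I_+(v_{\mathrm c})=I_{\mathrm c}$ and $I_+'(v_{\mathrm c})=0$. So $D_{\beta,+}$ is constant on the window up to a factor $1+O(\beta^{-1/3})$. The window has length $2C\beta^{-2/3}$. It remains to note that $z\Rc(\Rc-1)^2=G_\kappa^3\beta$ and $z^{3/2}\Rc^{-5/2}=\kappa^{-1}(\kappa-1)^{5/2}\beta^{3/2}$.
\end{proof}

\subsection{Proof of the capillary wave limit}\label{s:pfclt}

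\begin{proof}[Proof of Theorem~\ref{t:clt}]
Take $v_0=\pi R^2$ and $w=1$. By \eqref{e:final}, \eqref{e:mecke} and Proposition~\ref{p:rep}, it suffices to treat the outer curve of a contour with law $\mathsf Q_v/\cI(v)$, where $v\to v_0$. We work on the event where the bounds of Proposition~\ref{p:key} hold.

Let $x_0$ be the mean of $\zeta$, and write $\zeta(u)=x_0-\ii r\e^{\ii u}(1+\Psi(u))$. The function $\e^{\ii\eta}-1$ differs from $\ii\rho\sum_{|k|\ge2}\hat\xi_k\e^{\ii ku}$ by $O(\lambda^{-2/3})$ in $L^1$. Integrating $\zeta'=r\e^{\ii u}\e^{\ii\eta}$, we get, uniformly in $u$,
\[
\frac{\sqrt\lambda}\rho\,\Psi(u)=-\sum_{|k|\ge2}\frac k{k+1}\hat H_k\e^{\ii ku}+O(\lambda^{-1/6}).
\]
The multiplier differs from $1$ by a square summable sequence, so it acts continuously on continuous periodic functions. Taking the real part replaces $\frac k{k+1}$ by $\frac{k^2}{k^2-1}$. By \eqref{e:Hlim}, $\sqrt\lambda\,\Psi$ is tight and $\frac{\sqrt\lambda}\rho\re\Psi\Longrightarrow\cX$.

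By \eqref{e:outer}, every point of the outer curve has the form
\[
x_0-\ii\e^{\ii u}\bigl(r+r\Psi(u)+\e^{\ii y}\bigr),\qquad|y|\le\rho\|\xi\|_\infty=O(\lambda^{-11/36}).
\]
Its polar angle around $x_0$ is $u-\frac\pi2+o(1)$. Its distance from $x_0$ is
\[
\rho+r\re\Psi(u)+O(|\Psi(u)|^2+y^2)=\sqrt{v/\pi}+r\re\Psi(u)+o(\lambda^{-1/2}),
\]
uniformly in $u$, in probability. Now $r\rho/\sqrt\lambda=[1+o(1)]\sqrt{R/z}$, and $\cX$ is continuous and stationary. This proves the claimed convergence for the radial function around $x_0$.

The first Fourier coefficients of $\cX$ vanish. Hence the barycentre of the halo is $x_0+o(\lambda^{-1/2})$ in probability. The outer curve is close to a circle in position and direction, so the halo is also star-shaped around its barycentre. Moving the centre there changes the radial function by $o(\lambda^{-1/2})$.
\end{proof}

\appendix
\section{Bounds on the constant $\sigma$}\label{app}

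The potential in \eqref{e:osc} is $W_s(b)=\frac1{16}b^4+\frac s4b^2+\frac14s^2+\frac32b$. It is strictly increasing in $s\ge0$. So $\mathsf E$ is continuous and strictly increasing on $[0,\infty)$, and it suffices to show that $\mathsf E(1.11)<0<\mathsf E(1.16)$.

For the first inequality, take the trial function whose square is the normal density with mean $-1.2$ and variance $\frac12$. Its kinetic energy is $\frac12$, and the second and fourth moments are $1.94$ and $7.1436$. Hence
\[
\mathsf E(1.11)\le0.5+\tfrac{7.1436}{16}+\tfrac{1.11\cdot1.94}4+\tfrac{1.11^2}4-1.8=-0.00715 .
\]

For the second, put $x=b+1.2$ and $\phi=0.03+0.9375x-0.16x^2$. Expanding $\int(\psi'+\phi\psi)^2\ge0$ for the ground state $\psi$ shows that $\mathsf E(s)\ge\inf(W_s-\phi^2+\phi')$. We have $W_{1.16}=0.0625x^4-0.3x^3+0.83x^2+0.372x-0.9164$, and therefore
\begin{align*}
W_{1.16}-\phi^2+\phi'&=0.0369x^4-0.03930625x^2-0.00425x+0.0202\\
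&\ge0.0369x^4-0.042x^2+0.018 .
\end{align*}
The last polynomial has a positive minimum, because $0.042^2<4\cdot0.0369\cdot0.018$.

\end{document}
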